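\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\f{\frac}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Low Zeroes of All Automorphic L-functions,\\ without the Riemann Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The lowest zero of the Riemann $\zeta$ function has height about $14.13$. We prove that the standard L-function of every cusp form on $GL_n$ has a nontrivial zero of height less than $18$. Apart from finitely many exceptions, counted over all degrees and conductors together, it has one of height less than $15$. Over any number field other than $\Q$ there is always a zero of height less than $14$, so that $\zeta$ is never beaten there. In each case the number of such zeroes is comparable to the logarithm of the analytic conductor, with absolute constants. We also bound the total size of all long gaps between zeroes of all cuspidal L-functions. Neither the Riemann hypothesis nor the Ramanujan conjecture is assumed. The tools are Weil's explicit formula and an inequality of Hodge index type, which reduces the finiteness statement to a calculation with the first three zeroes of $\zeta$.
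\end{abstract}

\section{Introduction}

This paper concerns a question of Odlyzko \cite{Od}, taken up by Miller in \cite{Mi}:
\begin{quotation}
How high can the first zero of an automorphic L-function be, and can it exceed the height $14.1347\ldots$ attained by $\zeta$?
\end{quotation}
Miller treated cusp forms of real archimedean type and cusp forms on $GL_2$. Their L-functions either have a lower zero than $\zeta$ or violate the generalized Riemann hypothesis (GRH). Some restriction seems necessary: Bober, Conrey, Farmer, Fujii, Koutsoliotas, Lemurell, Rubinstein and Yoshida \cite{B+} gave numerical evidence for an L-function of degree $4$ whose first zero has height $14.496$. Assuming GRH and the Ramanujan conjecture, they proved that every entire L-function has a zero of height at most $22.67$. K\"uhn, Robles and Zaharescu \cite{KRZ} lowered this conditional bound to $20.77$. Unconditional bounds of Littlewood--Siegel type, in terms of the degree and analytic conductor, are given by Zhao \cite{Zh}.

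Throughout, $\pi$ is a unitary cuspidal automorphic representation of $GL_n$ over a number field, and a \emph{zero} is a zero of its completed L-function. Let $C(\pi)$ be the analytic conductor. Let $N_\pi(T)$ count the zeroes $\rho$ with $|\Im\rho|<T$, with multiplicity. The function $L(s,\pi)$ is entire unless it is a translate of a Dedekind zeta function. All the theorems below are unconditional, and the implied constants are absolute.

\begin{thm}\label{all}
If $L(s,\pi)$ is entire, it has a zero with $|\Im\rho|<18$. In fact
$$N_\pi(18)\asymp\log C(\pi).$$
\end{thm}

The second assertion is a precise form of the principle behind \cite{Mi}, that the size of a representation is reflected in its low zeroes. It holds uniformly in the degree.

By a \emph{twist} of $\pi$ we mean $\pi\otimes|\det|^{it}$ with $t$ real. Twisting translates the zeroes vertically, and at most one twist has trivial central character.

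\begin{thm}\label{finite}
Let $\pi$ range over the cuspidal representations of all the groups $GL_n$ over $\Q$. Outside the twists of finitely many $\pi$, there is a zero with $|\Im\rho|<15$, and
$$N_\pi(15)\asymp\log C(\pi).$$
\end{thm}

Over the other number fields we answer Odlyzko's question completely. For $\pi$ on $GL_n$ over $E$, let $d=n[E:\Q]$ be the degree of $L(s,\pi)$ and $q$ its conductor, which includes the factor $|\mathrm{disc}\,E|^n$.

\begin{thm}\label{fields}
Suppose $L(s,\pi)$ is entire and $q\ge1.6^{\,d}$. (The inequality is automatic if $E\ne\Q$.) Then there is a zero with $|\Im\rho|<14$, and $N_\pi(14)\asymp\log C(\pi)$.
\end{thm}

The proof also produces such a zero for $\zeta_E$, $E\neq\Q$, which is the case considered by Odlyzko.

Two things are not proved here. We do not show that our zeroes lie on the critical line. Nor do we decide whether some $\pi$ over $\Q$ really has a higher first zero than $\zeta$, as the example of \cite{B+} suggests.

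\subsection*{Application to gaps}

A \emph{gap} of $\pi$ is an open interval between consecutive ordinates of zeroes. Applied to the twists of $\pi$, Theorem~\ref{all} shows that every gap is shorter than $36$. This is the value suggested by Bober in the conditional setting (see \cite[\S2]{B+}); the conditional bound of \cite{KRZ} is $41.54$. Gaps longer than $30$ satisfy a single inequality involving all L-functions at once.

\begin{thm}\label{gaps}
Let $\pi$ run over the twist classes of cuspidal representations of all $GL_n$ over $\Q$ with entire L-function, and let $n_\pi$ be the degree. Then
$$\sum_\pi n_\pi^2\sum_{\text{\rm gaps }I\text{\rm\ of }\pi}\max(|I|-30,\,0)<1500.$$
\end{thm}

For example, every cuspidal L-function of degree at least $28$ has a zero of height less than $16$.

\subsection*{The method}

We use the positivity technique of Stark, Odlyzko, Serre, Poitou and Mestre \cite{Od,Po,Me}. There, dividing a test function by $\cosh(x/2)$ makes its transform positive throughout the critical strip. Lemma~\ref{sign} adapts this device to functions which must be negative outside a box. With suitable test functions it gives Theorems~\ref{all} and \ref{fields}.

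Theorems~\ref{finite} and \ref{gaps} use Rankin--Selberg L-functions as well. Their explicit formula was applied to vanishing theorems in \cite{Mi}, and was treated as a quadratic form on sums of cusp forms by Chenevier and Lannes \cite{CL}. Chenevier \cite{Ch} showed that its archimedean part has Lorentzian signature on algebraic types, and deduced a finiteness theorem uniform in the degree. We use the same signature property at all places and for all types. It bounds a sum over the zeroes of $L(s,\pi)$ from below by a sum over the zeroes and poles of $\zeta$.

\section{L-functions and positivity}

Write
$$\xi(s,\pi)=q^{s/2}\prod_{j=1}^d\Gamma_\R(s+\eta_j)\,L(s,\pi),\qquad
-\f{L'}{L}(s,\pi)=\sum_{m\ge2}\f{\Lambda(m)a_\pi(m)}{m^s},$$
where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$, and put $C(\pi)=q\prod_j(3+|\eta_j|)$. We use the same notation for Rankin--Selberg L-functions $L(s,\pi\times\tilde\sigma)$ over $\Q$.

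All these Euler products converge absolutely for $\Re s>1$. The completed functions have order one, satisfy the usual functional equation, and have their zeroes in $0\le\Re s\le1$. The function $\xi(s,\pi\times\tilde\sigma)$ is entire unless $\sigma$ is a twist of $\pi$, and $\xi(s,\pi\times\tilde\pi)$ has just two simple poles, at $0$ and $1$. See \cite[Chapter 5]{IK} and \cite{RS} for these facts.

We describe local factors by their Langlands parameters. By unitarity and the Jacquet--Shalika bound \cite{JS}, each local parameter of $\pi$ is a direct sum of tempered parameters $\tau$ and of pairs $\tau|\cdot|^{\theta}\oplus\tau|\cdot|^{-\theta}$ with $\tau$ tempered and $0<\theta<\f12$. This has three consequences.
\begin{itemize}
\item[(L1)] The $\eta_j$ fall into singletons $\eta$ and pairs $\eta\pm\theta$, where $\Re\eta\ge0$ and $0<\theta<\f12$.
\item[(L2)] $|a_\pi(m)|\le d\cosh(\f12\log m)$.
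\item[(L3)] Each local parameter of $\tilde\pi$ is the complex conjugate of that of $\pi$.
\end{itemize}

\subsection{The explicit formula}

A \emph{test function} is a smooth $F$ on $\R$ with $F(-x)=\overline{F(x)}$, such that $F,F',F''$ are $O(e^{-a|x|})$ for some $a>\f12$. Put $\hat F(z)=\int F(x)e^{izx}dx$. Writing each zero or pole of $\xi$ as $\f12+iz$, let
$$Z_\pi(F)=\sum_{\rm zeroes}\Re\hat F(z)-\sum_{\rm poles}\Re\hat F(z).$$
Weil's formula \cite{Me,RS} reads
\begin{equation}\label{weil}
Z_\pi(F)=F(0)\log q+\sum_{j}\ell(Fe^{-\eta_jx})-2\sum_m\f{\Lambda(m)}{\sqrt m}\Re\big(a_\pi(m)F(\log m)\big),
\end{equation}
where
$$\ell(F)=-F(0)\log\pi+\int_0^\infty\Big(F(0)\f{e^{-2x}}{x}-w(x)\Re F(x)\Big)dx,\qquad w(x)=\f{2e^{-x/2}}{1-e^{-2x}}.$$
It holds equally for $\pi\times\tilde\sigma$. The term $\ell(Fe^{-\eta x})$ is an integral of $\Gamma_\R'/\Gamma_\R(s+\eta)$ along a vertical line just to the right of $1$. Stirling's formula therefore gives
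\begin{equation}\label{stirling}
\ell(Fe^{-\eta x})=F(0)\log(3+|\eta|)+O_F(1),\qquad\Re\eta\ge-\tfrac12.
\end{equation}

\subsection{Locating zeroes without GRH}

Fix $a\ge\f12$. For $|y|<a$, the Poisson kernel of the strip is
$$P_y(t)=\f1{2a}\cdot\f{\cos(\pi y/2a)\cosh(\pi t/2a)}{\sinh^2(\pi t/2a)+\cos^2(\pi y/2a)}>0,\qquad
\int P_y(t)e^{itx}dt=\f{\cosh yx}{\cosh ax}.$$
If $k$ is real and integrable, $K(x)=\int k(t)e^{-itx}dt$, and $F=K/\cosh ax$, then
\begin{equation}\label{poisson}
\Re\hat F(t+iy)=2\pi\,(k*P_y)(t).
\end{equation}
Similarly $F=\sech 2x$ has $\Re\hat F(t+iy)=2\pi P_y(t)$, with $a=2$. For this $F$, formulas (\ref{weil}), (\ref{stirling}) and (L2) give $N_\pi(18)\ll\log C(\pi)$. So only the lower bounds in our theorems need proof.

\begin{lem}\label{sign}
Let $k$ be real, even, bounded and integrable, with $k(t)\le0$ for $t>H$. Suppose that $k(H+t)+k(H-t)\le\kappa(t)$ for almost all $t>0$, where $\kappa\le0$ on some interval $(0,t_0)$, $\kappa\ge0$ on $(t_0,\infty)$, and $\int_0^\infty\kappa P_0\le0$. If $F=K/\cosh ax$ is a test function, then
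$$\Re\hat F(z)\le0\qquad\text{for }|\Re z|\ge H,\ |\Im z|\le\tfrac12.$$
Consequently, if $L(s,\pi)$ is entire and $t\in\R$,
\begin{equation}\label{count}
Z_\pi(Fe^{-itx})\le2\pi\|k\|_\infty\cdot\#\{\rho:|\Im\rho-t|<H\}.
\end{equation}
\end{lem}

\begin{proof}
With $c=\cos(\pi y/2a)$, the ratio
$$\f{P_y(t)}{P_0(t)}=\f{c}{1-(1-c^2)\sech^2(\pi t/2a)}$$
is nonincreasing for $t>0$. Hence
$$(k*P_y)(H)\le\int_0^\infty\kappa P_y\le\f{P_y(t_0)}{P_0(t_0)}\int_0^\infty\kappa P_0\le0.$$
The function $(k*P_y)(t)$ is bounded and harmonic on the half-strip $t>H$, $|y|<a$. We have just seen that it is nonpositive on the vertical side. Its upper limits on the two horizontal sides are nonpositive because $k\le0$ there. By the maximum principle for bounded functions it is nonpositive inside. Now use (\ref{poisson}) and evenness, together with continuity if $a=\f12$. Each zero inside the box contributes at most $2\pi\|k\|_\infty$, which gives (\ref{count}).
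\end{proof}

When $a=\f12$ we have $P_0(t)=\sech\pi t$, so $\int_0^\infty P_0=\f12$ and $\int_0^\infty t^2P_0=\f18$. For smooth $k$ we may take $\kappa(t)=2k(H)+t^2\sup k''$, and the condition on $\kappa$ becomes
\begin{equation}\label{smooth}
k(H)+\tfrac18\sup k''\le0.
\end{equation}

\subsection{A criterion}

\begin{prop}\label{crit}
Let $K$ be a Gaussian times a real cosine polynomial, with $K(0)>0$, and let $F=K/\cosh(x/2)$. Put
$$U(r)=\ell(K\cos rx),\qquad U_*=\inf_{r\in\R}U(r),\qquad S=2\sum_m\f{\Lambda(m)}{\sqrt m}|K(\log m)|.$$
Then every $\pi$ satisfies
\begin{align}
Z_\pi(F)&\ge K(0)\log q+d\,(U_*-S),\label{c1}\\
Z_\pi(F)&\ge K(0)\log C(\pi)-O_K(d).\label{c2}
\end{align}
\end{prop}

\begin{proof}
By (L2), the last term of (\ref{weil}) is at most $dS$ in absolute value. So (\ref{c2}) follows from (\ref{stirling}).

The function $M(\eta)=\ell(Fe^{-\eta x})$ is harmonic on $\C$, and it tends to $+\infty$ as $\eta\to\infty$ in $\Re\eta\ge-\f12$. Consider
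$$\tfrac12\big(M(\theta+ir)+M(-\theta+ir)\big)=\ell(F\cosh\theta x\,\cos rx).$$
This is harmonic in $\theta+ir$ and equals $U(r)$ when $\theta=\pm\f12$. It is therefore at least $U_*$ for $|\theta|\le\f12$. Now fix such a $\theta$ and apply the minimum principle in the half-plane $\Re\eta\ge0$. We get $M(\eta+\theta)+M(\eta-\theta)\ge2U_*$ there. By (L1), $\sum_jM(\eta_j)\ge dU_*$, which proves (\ref{c1}).
\end{proof}

\section{Three test functions}

\subsection{Two sums of Gaussians}

Let $K_1$ and $K_2$ be the functions $K(x)=e^{-3x^2/2}\sum_jc_j\cos jx$ with the following coefficients:
$$\begin{array}{c|rrrrrrrrr|c|c}
j&1&3&5&7&9&11&13&15&17&K(0)&\sum|c_j|\\\hline
K_1&28&-18&17&5&19&27&2&49&-15&114&180\\
K_2&0&2&1&0&1&3&-1&0&0&6&8
\end{array}$$
The first row was chosen so that $K_1$ almost vanishes at $\log2$ and $\log3$. Up to a positive factor, the corresponding functions $k_1,k_2$ are
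$$k(t)=\sum_jc_j\big(e^{-(t-j)^2/6}+e^{-(t+j)^2/6}\big).$$

\begin{lem}\label{g1}
Lemma~\ref{sign} applies, with $a=\f12$, to $k_1$ with $H=18$ and to $k_2$ with $H=14$.
\end{lem}

\begin{proof}
In each case the rightmost Gaussian has a negative coefficient. At $t=H$ it outweighs all the positive terms together, by more than $1.72$ for $k_1$ and $0.16$ for $k_2$. The ratio of any other Gaussian to the rightmost one decreases with $t$, so $k(t)<0$ for all $t\ge H$.

At the multiples of $\f14$, the largest values of the second derivatives are $k_1''(3)=11.89\ldots$ and $k_2''(13.5)=0.74\ldots$. Since $|k^{(4)}|\le\f23\sum|c_j|$, linear interpolation of $k''$ on this mesh is in error by at most $\f1{192}\sum|c_j|$. Thus $k_1''<13$ and $k_2''<1$ everywhere, and (\ref{smooth}) holds.
\end{proof}

\begin{lem}\label{g2}
For $K_1$ we have $U_*\ge2$ and $S\le1.9$. For $K_2$ we have $U_*\ge-2.1$ and $S\le0.7$.
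\end{lem}

\begin{proof}
The terms $m=2,3,4,5,7$ of $S$ are at most
$$0.03,\ 0.01,\ 0.06,\ 1.03,\ 0.43\ \text{ for }K_1,\qquad 0.33,\ 0.14,\ 0.11,\ 0.05,\ 0.02\ \text{ for }K_2.$$
The remaining terms total at most $0.0017\sum|c_j|$. This bounds $S$.

Next, $U$ is even, and $U(r)=\f12\sum_jc_j\big(u(r-j)+u(r+j)\big)$, where
$$u(r)=\ell(e^{-3x^2/2}\cos rx)=\f1{\sqrt{6\pi}}\int_\R\Big(\Re\f{\Gamma'}{\Gamma}\Big(\f14+\f{it}2\Big)-\log\pi\Big)e^{-(t-r)^2/6}dt.$$
The function $u$ is even and increases with $|r|$, since the bracket does. By Stirling's formula it is within $0.02$ of $\log(r/2\pi)$ for $r\ge21$; the next term of the expansion is $-37/(24r^2)$. Table~\ref{tabU} lists the values we need.

\begin{table}[ht]
$$\begin{array}{r|r|r|r||r|r|r|r}
r&u(r)&U_1(r)&U_2(r)&r&u(r)&U_1(r)&U_2(r)\\\hline
0&-2.258&6.2&-1.13&11&0.547&5.6&-0.18\\
1&-2.054&10.0&-1.30&12&0.636&9.6&1.01\\
2&-1.568&18.5&-1.67&13&0.718&14.1&2.40\\
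3&-1.039&25.4&-1.94&14&0.793&19.9&3.55\\
4&-0.617&26.8&-1.90&15&0.863&31.2&4.34\\
5&-0.317&23.7&-1.56&16&0.929&49.9&4.88\\
6&-0.099&19.3&-1.12&17&0.990&71.6&5.32\\
7&0.072&14.9&-0.84&18&1.048&90.2&5.73\\
8&0.215&10.2&-0.81&19&1.102&103.3&6.12\\
9&0.339&6.0&-0.92&20&1.154&112.5&6.48\\
10&0.448&4.1&-0.82&21&1.203&120.1&6.82
\end{array}$$
\caption{The function $u$, and the functions $U$ belonging to $K_1$ and $K_2$, to within one unit in the last place.}\label{tabU}
\end{table}

To pass from integers to all $r$, note that $xw(x)<1.51$. Hence
$$|U^{(4)}(r)|\le\int_0^\infty x^4|K(x)|w(x)\,dx\le1.51\cdot\tfrac29\sum|c_j|.$$
Cubic interpolation at $i-1,i,i+1,i+2$ has error at most $\f3{128}\sup|U^{(4)}|$ on $[i,i+1]$. Writing $\Delta_i=U(i+1)-2U(i)+U(i-1)$, we obtain on that interval
$$U(r)\ge\min\big(U(i),U(i+1)\big)-\tfrac18\max(\Delta_i,\Delta_{i+1},0)-0.0079\sum|c_j|.$$
By the table, for $0\le r\le20$ this is at least $4.0-0.48-1.43>2$ for $K_1$, and at least $-1.95-0.06-0.07>-2.1$ for $K_2$.

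Finally let $r\ge20$. Let $c^+$ and $-c^-$ be the sums of the positive and of the negative coefficients. By monotonicity,
$$U(r)\ge\tfrac12c^+\big(u(5)+u(r+1)\big)-c^-u(r+17).$$
Here $u(5)>-0.32$, $u(r+1)>1.18$ and $u(r+17)-u(r+1)<0.61$. Taking $(c^+,c^-)=(147,33)$ and $(7,1)$ gives $U_1(r)>4$ and $U_2(r)>0$.
\end{proof}

\subsection{A step function}

Let $k_3$ be the even function which vanishes for $|t|>15$ and equals $v_j$ on the interval $15-\f j2<t<15-\f{j-1}2$. Here $v_1,\ldots,v_{30}$ are
$$\begin{array}{rrrrrrrrrrrrrrr}
-4&9&16&19&21&21&19&16&13&11&11&12&13&13&13\\
12&9&7&6&6&6&6&6&7&9&10&10&10&9&9.
\end{array}$$
Then $\int k_3=325$ and $\int k_3^2=4321$. The squares of all the jumps of $k_3$ add up to $594$. For $\lambda\le1$ and $a>\f12$ put
\begin{equation}\label{KG}
K(x)=\f1{325}\int k_3(t)e^{-i\lambda tx}dt,\qquad G(x)=\sech ax,\qquad W=Z_\zeta(K^2G).
\end{equation}
Thus $K$ is real and even, $K(0)=1$, and $W$ is a sum over the zeroes and poles of the completed Riemann $\zeta$ function.

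\begin{lem}\label{step}
If $(\lambda,a)$ is close enough to $(1,\f12)$, then Lemma~\ref{sign} applies to $F=KG$ with $H=15\lambda$, and $W>4\pi/1500$.
\end{lem}

\begin{proof}
We prove strict inequalities in the limit $(\lambda,a)\to(1,\f12)$.

For the first claim let $\kappa$ take the values $-4,9,16,21$ on $(0,\f12)$, $(\f12,1)$, $(1,\f32)$, $(\f32,\infty)$. With $T(x)=\f2\pi\arctan e^{-\pi x}$,
$$\int_0^\infty\kappa(t)\sech\pi t\,dt=-2+13\,T(\tfrac12)+7\,T(1)+5\,T(\tfrac32)<-0.08.$$

For the second claim let $R=k_3*k_3$, which is supported in $[-30,30]$. The poles contribute $-2\int K^2G\cosh(x/2)\,dx$ to $W$. By Plancherel's theorem this tends to $-4\pi\cdot4321/325^2$. By (\ref{poisson}), a pair of zeroes $\f12\pm i\gamma$ on the critical line contributes $4\pi(R*P_0)(\gamma)/325^2$ in the limit. We work in units of $4\pi/325^2$.

Up to height $37$, $\zeta$ has five pairs of zeroes, all simple and on the line. For the others we use the bounds $P_y(t)\le3e^{-3t}$ (valid for $t\ge7$ and $a$ near $\f12$) and $\|R\|_1\le333^2$, and the fact that there are fewer than $X^2$ zeroes of height between $0$ and $X$. Their total contribution is less than $0.5$ in absolute value.

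The function $R$ is piecewise linear with nodes in $\f12\mathbb Z$. Setting $v_{61-j}=v_j$, we have $R(30-\f m2)=\f12\sum_{i+j=m+1}v_iv_j$. If $\delta(\tau)$ is the jump of $R'$ at the node $\tau$, then
$$(R*P_0)(\gamma)=R(\gamma)+\sum_\tau\delta(\tau)\,\omega(|\gamma-\tau|),$$
where
$$\omega(x)=\int_x^\infty(t-x)\sech\pi t\,dt=\f2{\pi^2}\sum_{j\ge0}\f{(-1)^je^{-(2j+1)\pi x}}{(2j+1)^2}.$$
Table~\ref{tabW} gives $R(\gamma)$ and the terms from the five nodes nearest to $\gamma$.

\begin{table}[ht]
$$\begin{array}{c|r|c|c|r}
\gamma&R(\gamma)&\tau&\delta(\tau)&\sum\delta\,\omega\\\hline
14.134725&1752.68&13,\ldots,15&26,\ 26,\ -21,\ -22,\ -29&-3.59\\
21.022040&1582.20&20,\ldots,22&-48,\ -88,\ -98,\ -68,\ 23&-23.81\\
25.010858&1128.49&24,\ldots,26&-2,\ -66,\ -120,\ -116,\ -78&-30.06\\
30.424876&0&29.5,\ldots,31.5&-104,\ 16,\ 0,\ 0,\ 0&-0.31
\end{array}$$
\caption{The contribution of the first zeroes of $\zeta$ to $W$.}\label{tabW}
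\end{table}

The second and last columns add up to more than $4405.5$. Since $R''=k_3'*k_3'$, the Cauchy--Schwarz inequality gives $|\delta(\tau)|\le594$. Also $\omega(x)\le2\pi^{-2}e^{-\pi x}$. So the omitted nodes contribute less than $3$ in absolute value to each row, and the fifth zero, at $32.935\ldots$, contributes less than $0.1$. In the limit, therefore,
$$\f{325^2}{4\pi}\,W>4405.5-12-0.1-0.5-4321>71.$$
As $325^2/71<1500$, the lemma follows.
\end{proof}

\section{Low zeroes for every L-function}

\begin{proof}[Proof of Theorem~\ref{all}]
Take $F=K_1/\cosh(x/2)$. By (\ref{c1}) and Lemma~\ref{g2}, $Z_\pi(F)\ge d/10$. Inserting this in (\ref{c2}) gives $Z_\pi(F)\gg\log C(\pi)$. By Lemma~\ref{g1} and (\ref{count}), $Z_\pi(F)\ll N_\pi(18)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fields}]
Take $F=K_2/\cosh(x/2)$. Now (\ref{c1}) gives
$$Z_\pi(F)\ge d\,(6\log1.6-2.8)>d/100,$$
and we conclude as before with $H=14$. If $E\ne\Q$, then $q^{1/d}$ is at least the root discriminant of $E$. This is at least $\sqrt3$ for quadratic fields, and exceeds $2$ in higher degree by Minkowski's bound.
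\end{proof}

For $\zeta_E$ the two poles have $\hat F(\f i2)+\hat F(-\f i2)=2\hat K_2(0)>0$. The sum over the zeroes is then larger than $Z(F)$, so $\zeta_E$ also has a zero of height less than $14$ when $E\neq\Q$.

\section{Comparison with the zeroes of $\zeta$}

From now on the ground field is $\Q$. The finite part of the next lemma is known; see \cite[\S4]{LP}. For algebraic types, the archimedean part is closely related to the signature computation in \cite{Ch}.

\begin{lem}\label{psd}
Let $x\ge0$ and let $m$ be a prime power. As functions of the pair $(\pi,\sigma)$, both
$$a_{\pi\times\tilde\sigma}(m)\qquad\text{and}\qquad A_{\pi\times\tilde\sigma}(x)=\sum_je^{-\eta_j(\pi\times\tilde\sigma)x}$$
are positive semidefinite Hermitian kernels.
\end{lem}

\begin{proof}
Let $m=p^h$. Write the parameters of $\pi_p$ and $\sigma_p$ as $\bigoplus V_e\otimes S_e$ and $\bigoplus V'_f\otimes S_f$. Here $V_e,V'_f$ are representations of the Weil group, and $S_e$ is the irreducible representation of $SL_2$ of dimension $e$. Let $\Phi$ be a Frobenius element and give the inertia group $I$ mass one. By (L3) and the Clebsch--Gordan rule,
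$$a_{\pi\times\tilde\sigma}(m)=\sum_{i\ge1}\int_I\Big(\sum_{e\ge i}m^{\f{i-e}2}\tr V_e(\Phi^hg)\Big)\overline{\Big(\sum_{f\ge i}m^{\f{i-f}2}\tr V'_f(\Phi^hg)\Big)}\,dg.$$
This is positive semidefinite.

Now let $V$ be a semisimple representation of $W_\R=\C^\times\cup\mathbf j\,\C^\times$. Its restriction to $\C^\times$ is a sum of characters $(z/|z|)^{2b_i}(z\bar z)^{\nu_i}$. Checking the irreducible cases shows that its gamma shifts satisfy
$$\sum_j e^{-\eta_jx}=\f{1+e^{-x}}2\sum_ie^{-(|b_i|+\nu_i)x}+\f{1-e^{-x}}2\,\tr V(\mathbf j\,e^{-x/2}).$$
For $V\otimes\overline{V'}$ the trace is the product of the trace on $V$ and the conjugate of the trace on $V'$. The sum over $i$ becomes
$$\sum_{i,l}e^{-|b_i-b'_l|x}\,e^{-\nu_ix}\,\overline{e^{-\nu'_lx}}.$$
Both are positive semidefinite, the second because $e^{-|b|x}$ is a positive definite function of $b$.
\end{proof}

\begin{prop}\label{hodge}
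Let $K,G,W$ be as in (\ref{KG}), and let $F=KG$. Let $\pi_1,\ldots,\pi_r$ be cuspidal of degrees $n_1,\ldots,n_r$, no two of them twists of each other. Let $f_i\ge0$ be bounded, compactly supported functions with $\sum_i\int f_i=1$, and put $\alpha_i(x)=\int f_i(t)e^{-itx}dt$. Then
\begin{equation}\label{main}
2\sum_{i=1}^r\f{Z_{\pi_i}(\alpha_iF)}{n_i}\ \ge\ W+D-4\pi\sum_{i=1}^r\f{\|f_i\|_2^2}{n_i^2},
\end{equation}
where
$$D=2\sum_m\f{\Lambda(m)}{\sqrt m}\,G(\log m)\,\Big|\sum_{i=1}^r\f{\alpha_i(\log m)a_{\pi_i}(m)}{n_i}-K(\log m)\Big|^2\ge0.$$
\end{prop}

\begin{proof}
Let $\pi_0$ be the trivial representation of $GL_1$, with $n_0=1$ and $\alpha_0=-K$. Then $\sum_{i\ge0}\alpha_i(0)=0$. We estimate
$$Q=\sum_{i,j=0}^r\f{Z_{\pi_i\times\tilde\pi_j}(\alpha_i\overline{\alpha_j}\,G)}{n_in_j}$$
in two ways.

First we use the right side of (\ref{weil}). Bushnell and Henniart \cite{BH} proved that $q_{\pi_i\times\tilde\pi_j}\le q_{\pi_i}^{n_j}q_{\pi_j}^{n_i}$. The numbers $\alpha_i(0)$, $i\ge1$, are nonnegative with sum $1$. So the conductors contribute
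$$\sum_{i,j\ge1}\alpha_i(0)\alpha_j(0)\f{\log q_{\pi_i\times\tilde\pi_j}}{n_in_j}-2\sum_{i\ge1}\alpha_i(0)\f{\log q_{\pi_i}}{n_i}\le0.$$
The gamma factors contribute $\ell(\Psi)$, where
$$\Psi=G\sum_{i,j\ge0}\f{\alpha_i\overline{\alpha_j}}{n_in_j}A_{\pi_i\times\tilde\pi_j}.$$
Here $\Psi(0)=0$, and $\Psi\ge0$ by Lemma~\ref{psd}. Hence $\ell(\Psi)=-\int_0^\infty w\Psi\le0$. For the primes, apply the Cauchy--Schwarz inequality to the kernel of Lemma~\ref{psd}. Since $a_{\pi_0\times\tilde\pi_0}(m)=1$, it gives
$$\sum_{i,j\ge0}z_i\overline{z_j}\,a_{\pi_i\times\tilde\pi_j}(m)\ge\Big|\sum_{i\ge0}z_i\,a_{\pi_i}(m)\Big|^2$$
for all complex $z_i$. Taking $z_i=\alpha_i(\log m)/n_i$, we conclude that $Q\le-D$.

Next we use the zeroes. The term $i=j=0$ of $Q$ is $W$. The terms $(i,0)$ and $(0,i)$ each equal $-Z_{\pi_i}(\alpha_iF)/n_i$. For $i,j\ge1$, the function $\alpha_i\overline{\alpha_j}$ is the Fourier transform of a nonnegative function, so by (\ref{poisson}) every zero of $\xi(s,\pi_i\times\tilde\pi_j)$ makes a nonnegative contribution. Poles occur only for $i=j$, and they subtract
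$$\f2{n_i^2}\int|\alpha_i|^2\,G\cosh(x/2)\,dx\le\f{4\pi\|f_i\|_2^2}{n_i^2}.$$
Combining this lower bound with $Q\le-D$ gives (\ref{main}).
\end{proof}

\section{Finiteness of the exceptions}

\begin{proof}[Proof of Theorem~\ref{gaps}]
Take $\lambda=1$ and $a$ as in Lemma~\ref{step}. Choose finitely many gaps longer than $30$, belonging to representatives $\pi_1,\ldots,\pi_r$ of distinct twist classes. Let $X_i$ be the set of $t$ for which $(t-15,t+15)$ lies in one of the chosen gaps of $\pi_i$. Then $M=\sum n_i^2|X_i|$ is the corresponding partial sum of the series in the theorem.

Let $f_i$ be $n_i^2/M$ times the indicator function of $X_i$. By (\ref{count}),
$$Z_{\pi_i}(\alpha_iF)=\int f_i(t)\,Z_{\pi_i}(Fe^{-itx})\,dt\le0.$$
Also $\sum\|f_i\|_2^2/n_i^2=1/M$. So (\ref{main}) gives $M\le4\pi/W$. This bound is independent of the chosen gaps and is less than $1500$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
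We may discard the twist class of $\zeta$, so that all our L-functions are entire. Fix $\lambda<1$ and $a$ as in Lemma~\ref{step}, and put $b=15(1-\lambda)$ and $\alpha(x)=\sin(bx)/bx$. For $\pi$ of degree $n$ let
$$Y(\pi)=Z_\pi(\alpha F)/n.$$
Averaging (\ref{count}) over $|t|\le b$ shows that $nY(\pi)\le c\,N_\pi(15)$ for an absolute constant $c$. It is therefore enough to prove $nY(\pi)\gg\log C(\pi)$ outside finitely many twist classes.

Call $\pi$ \emph{exceptional} if $Y(\pi)<W/4$. Suppose $\pi_1,\ldots,\pi_r$ are exceptional and lie in distinct twist classes. Put $M=2b\sum n_i^2$, and let $f_i$ be $n_i^2/M$ times the indicator function of $[-b,b]$. The left side of (\ref{main}) is twice a weighted mean of the $Y(\pi_i)$, so it is less than $W/2$. Hence $M<8\pi/W$, and $r$ is bounded. Thus only finitely many twist classes contain an exceptional representation.

Now let $\pi$ be any other representation. Proposition~\ref{hodge}, with $r=1$ and $\alpha_1=\alpha$, gives $D\le2Y(\pi)+2\pi/b$. The constant
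$$B=2\sum_m\f{\Lambda(m)}{\sqrt m}(K^2G)(\log m)$$
is finite because $a>\f12$. In the prime sum of the explicit formula for $Y(\pi)$, write $\alpha a_\pi/n=K+(\alpha a_\pi/n-K)$. The Cauchy--Schwarz inequality bounds that sum by $B+\sqrt{BD}$. By (\ref{weil}) and (\ref{stirling}),
$$\f{\log C(\pi)}n\le Y(\pi)+B+\sqrt{BD}+O(1)\ll Y(\pi),$$
where the last step uses $Y(\pi)\ge W/4$.
\end{proof}

\subsection*{Remarks}

Theorems~\ref{all} and \ref{fields} use only the explicit formula, the location of the zeroes in the critical strip, (L1), (L2) and $q\ge1$. They apply to any entire L-function with these properties, for instance an entire Artin L-function. Theorems~\ref{finite} and \ref{gaps} depend on automorphy through Rankin--Selberg theory.

The constants $18$, $15$ and $1500$ have not been optimized. We do not know whether $15$ can be replaced by the height of the first zero of $\zeta$.

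\end{document}
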